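\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{hypothesis}{Hypothesis}[section]
\newcommand{\pf}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{{\mathbb S}^1}
\newcommand{\Tt}{{\mathbb T}^2}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}

\title{Boltzmann--Grad limit and flocking at large time scales\\
in the Bertin--Droz--Gr\'egoire swarm model}
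\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the swarm model of Bertin, Droz and Gr\'egoire (BDG) in its original,
space-dependent form. In this model, $N$ particles move at unit speed on the
two-dimensional torus and tumble at random times. When two of them come to
distance $\varepsilon$, they take their average direction up to some noise. We
derive the BDG kinetic equation in the Boltzmann--Grad limit $N\varepsilon=\alpha$,
on every time interval on which its solution is bounded. If this solution
approaches a stable attractor, we show that the particle system stays close to the
attractor up to time $N^K$, for every $K$. On these time scales, the isotropic state
persists below the critical density predicted by BDG. Slightly above this density,
flocks persist and propagation of chaos fails.
\end{abstract}

\section{Introduction}

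Much of the continuum theory of swarming rests on a Boltzmann equation proposed by
Bertin, Droz and Gr\'egoire \cite{BDG}. These authors replaced the alignment rule
of the Vicsek model \cite{Vicsek} by binary collisions of self-propelled particles.
Assuming molecular chaos, they obtained a kinetic equation and deduced from it a
transition to collective motion. The assumption is a delicate one, since the
collisions tend to make the particles travel together. Carlen, Chatelin, Degond and
Wennberg \cite{CCDW} pointed out that the derivation had no rigorous justification.
As a first step, they studied space-homogeneous caricatures in which the colliding
pair is picked at random. These caricatures propagate chaos on bounded time
intervals \cite{CDW}. At large times, chaos is lost in the rescaled `Choose the
Leader' process, and the simulations of \cite{CCDW} suggest the same for the BDG rule.

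This leaves two questions. Does the particle system of \cite{BDG} obey the BDG
equation? And what does it do at times which grow like a power of the particle
number? In this work, we address both for the model of \cite{BDG} itself. Every
contact produces a collision, the collisions are instantaneous, and no recollision
is suppressed.

We first show that the empirical measure converges to the solution of the BDG
equation as long as this solution is bounded. There is no smallness condition on
the time, the density or the datum. Our main result concerns much longer times.
Suppose that the kinetic solution approaches a stable attractor. Then the empirical
measure stays near this attractor up to time $N^K$, for every $K$, with a failure
probability smaller than any power of $N$. During this time, a typical particle
collides about $N^K$ times, so the collision histories are very far from being trees.

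We then apply this result to the flocking transition. Below the critical density of
\cite{BDG}, chaos propagates near the isotropic state up to time $N^K$. Slightly
above it, the particles keep a nonzero mean velocity for equally long times, and
there are chaotic initial laws for which chaos is lost.

Rigorous kinetic limits for swarms have mostly been of mean-field type, see e.g.\
\cite{BCC}. In the Boltzmann--Grad scaling, Lanford \cite{Lanford} treated hard
spheres for short times, and Illner and Pulvirenti \cite{IP} treated a rare gas
dispersing in vacuum. Deng, Hani and Ma \cite{DHM} covered the lifespan of a regular
solution, and their result was extended to potentials in \cite{DJW,OAI}. The method
of \cite{DHM} reaches times of the order of a power of $\log|\log\varepsilon|$.
These works concern Hamiltonian dynamics, whereas BDG collisions do not preserve
phase-space volume. Times polynomial in $1/\varepsilon$ have been reached for the
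Lorentz gas, which is linear \cite{LT}. For stochastic hard spheres, Rezakhanlou
\cite{Rez} proved convergence on all bounded time intervals when the probability
that an encounter produces a collision tends to zero. We know of no earlier
Boltzmann--Grad limit on polynomial time scales for a nonlinear gas which keeps
colliding. Our proof uses the collision noise in an essential way and does not
apply to deterministic hard spheres.

We do not use the BBGKY hierarchy. We continue each free flight as a ray and regard
the collisions as a greedy matching in the graph of crossings between rays. The
starting points of the rays depend on the whole past. The key observation is that
the random directions alone make this graph locally a Poisson tree, however the
starting points were selected, provided that they do not concentrate. No independence
has to be propagated in time, and so no correlation error accumulates. Several
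tools are borrowed. Our replacement lemma is a martingale variant of polynomial
concentration \cite{KV}. Local limits of graphs \cite{AS} are a standard way to
analyze greedy algorithms \cite{KMMS}, and alternating bounds for matchings go back
to Karp and Sipser \cite{KS}. Trees of potential collisions were used for kinetic
annihilation in \cite{MT}. The passage to large times is in the spirit of
asymptotic pseudotrajectories \cite{BH}.

The paper is organized as follows. Section \ref{sec_model} presents the particle
model and its kinetic equation. The limit theorems are stated in section
\ref{sec_limit} and applied to flocking in section \ref{sec_flock}. Section
\ref{sec_conclusion} concludes. The proofs of the limit theorems occupy two
appendices.

\section{The particle model and its kinetic equation}
\label{sec_model}

\subsection{The BDG dynamics}

Particle $i\in\{1,\dots,N\}$ has a position $x_i\in\Tt=\R^2/\mathbb Z^2$ and a
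velocity $v_i\in\Sp$. We regard $\Sp$ as the group of unit complex numbers, write
$v^*$ for the conjugate, and normalize $dv$ to have mass one. The particles move by
$\dot x_i=v_i$, and their velocities change at two kinds of {\em events}.

\begin{itemize}
\item[-] {\em Tumbles.} At rate $\lambda$, the velocity $v_i$ is replaced by
$wv_i$, where $w$ has density $g_0$.
\item[-] {\em Collisions.} When $|x_i-x_j|=\varepsilon$ and
$(x_i-x_j)\cdot(v_i-v_j)<0$, the two velocities are replaced by $w_i\hat v_{ij}$
and $w_j\hat v_{ij}$. Here $\hat v_{ij}=(v_i+v_j)/|v_i+v_j|$, and $w_i$, $w_j$
have density $g$.
\end{itemize}

All the noise variables are independent. The particles may overlap. Simultaneous
events, if any, are processed in a fixed order, each particle taking part in at
most one. The process is defined until the events accumulate. It is part of our
theorems that, on the events of large probability considered there, this does not
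happen in the time range considered.

\begin{hypothesis}
\label{hyp}
The numbers $\lambda>0$ and $\alpha>0$ are fixed, and $\varepsilon=\alpha/N$. The
densities $g$ and $g_0$ are continuous, positive and invariant under $w\mapsto w^*$.
The initial states are independent, with a common continuous and positive density
$f_0$ on $\Tt\times\Sp$.
\end{hypothesis}

The periodized Gaussian noises of \cite{BDG} satisfy this hypothesis.

\subsection{Kinetic equation and propagation of chaos}

The BDG equation is
\begin{equation}
\partial_tf+v\cdot\nabla_xf+(\lambda+\nu(f))f=\Gamma(f),
\label{eq_BDG}
\end{equation}
where, at each $(t,x)$,
\begin{align*}
\nu(f)(v)&=2\alpha\int|v-v_1|f(v_1)\,dv_1,\\
\Gamma(f)(v)&=\lambda\int g_0(vv_1^*)f(v_1)\,dv_1
+2\alpha\iint|v_1-v_2|\,g(v\hat v_{12}^*)f(v_1)f(v_2)\,dv_1dv_2 .
\end{align*}
By a solution we mean a nonnegative function of mass one which satisfies
(\ref{eq_BDG}) integrated along characteristics. Since $\nu$ and $\Gamma$ are
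locally Lipschitz on $L^\infty$, a bounded datum has a unique bounded solution for
short times. This solution continues as long as it stays bounded.

Let $\mu^N_t=N^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$ be the empirical measure, and
let $d$ be the bounded Lipschitz distance between probability measures. Let
$F_{N,k}(t)$ be the law of the first $k$ particles. The system is $f$-chaotic if
$F_{N,k}\to f^{\otimes k}$ weakly for every $k$. This is equivalent to
$d(\mu^N,f)\to0$ in probability \cite{Sznitman}. We say that a property holds
{\em with overwhelming probability} (w.o.p.) if it fails with probability
$O(N^{-q})$ for every $q$.

\section{The limit $N\to\infty$}
\label{sec_limit}

\subsection{The kinetic time scale}

\begin{theorem}
\label{thm_finite}
Assume Hypothesis \ref{hyp}. Let $f$ be a bounded solution of (\ref{eq_BDG}) on
$[0,T]$ with datum $f_0$. Then for every $\delta>0$, w.o.p.,
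$$\sup_{0\le t\le T}d(\mu^N_t,f(t))\le\delta .$$
In particular, the system is $f(t)$-chaotic for all $t\in[0,T]$.
\end{theorem}

\subsection{Large time scales}

At large times some stability is needed, since otherwise the kinetic equation
amplifies the fluctuations. We call {\em ancient} a bounded solution on
$(-\infty,0]$.

\begin{definition}
\label{def_stable}
A compact set $\cA\subset L^\infty(\Tt\times\Sp)$ of probability densities is
{\em stable} if there is $r>0$ with the following property: every ancient solution
which stays within $L^\infty$ distance $r$ of $\cA$ stays in $\cA$.
\end{definition}

A compact set which uniformly attracts one of its neighborhoods is stable in this
sense. The definition involves the kinetic equation only. The elements of $\cA$
need not be stationary or space-homogeneous. We can now state the main result.

\begin{theorem}
\label{thm_long}
Assume Hypothesis \ref{hyp}, and let $\cA$ be stable. Suppose that the solution $f$
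with datum $f_0$ is bounded on $[0,\infty)$ and that $d(f(t),\cA)\to0$ as
$t\to\infty$. Then for every $\delta>0$ there is $T$ such that, for every $K$,
w.o.p.,
$$\sup_{T\le t\le N^K}d(\mu^N_t,\cA)\le\delta .$$
\end{theorem}

Both theorems are proved in Appendix B, using the estimates of Appendix A. When
$\cA$ is a single equilibrium, they combine to give
\begin{equation}
\sup_{0\le t\le N^K}d(\mu^N_t,f(t))\le\delta\qquad\mbox{w.o.p.}
\label{eq_uniform}
\end{equation}
In general, $\mu^N_t$ is free to drift along $\cA$.

\begin{remark}
Over a time $N^K$, rare tight clusters of particles may form, and each collision in
such a cluster can provoke further ones. Most of Appendix A serves to show that these
cascades stay small and rare.
\end{remark}

\section{Flocking and loss of chaos}
\label{sec_flock}

\subsection{Stable equilibria}

Let $\gamma_k$ and $\gamma^0_k$ be the Fourier coefficients of $g$ and $g_0$. In this
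section we assume $\gamma_1>2/3$, and we set
$$\alpha_c=\frac{\pi\lambda(1-\gamma^0_1)}{8(\gamma_1-2/3)} .$$
For a space-homogeneous solution $f=\sum a_kv^k$, with $a_0=1$, equation
(\ref{eq_BDG}) reads
\begin{equation}
\dot a_k=-\lambda(1-\gamma^0_k)a_k+\frac{8\alpha}{\pi}\sum_n
\big[\gamma_kJ(2n-k)-J(2n)\big]a_na_{k-n},
\label{eq_Fourier}
\end{equation}
where
$$J(s)=\int_0^{\pi/2}\sin\theta\,\cos(s\theta)\,d\theta
=\frac{1-s\sin(s\pi/2)}{1-s^2},\qquad J(\pm1)=\frac12 .$$
The linearized collision operator $\cL$ at $f=1$ multiplies $a_k$ by
$$\omega_k=-\lambda(1-\gamma^0_k)+\frac{8\alpha}{\pi}\big[2\gamma_kJ(k)-1-J(2k)\big].$$
Thus $\omega_0=0$, and $\omega_1$ has the sign of $\alpha-\alpha_c$. The threshold
$\alpha_c$ and the coefficient $\xi$ in (\ref{eq_xi}) below were computed in \cite{BDG}.
See \cite{CCDW2} for the Fourier system and for a bifurcation theorem with a constant
collision kernel, and \cite{MSW} for stability in a related BGK model.

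\begin{proposition}
\label{prop_stable}
(i) If $\alpha<\alpha_c$, the set $\{1\}$ is stable.

\noindent
(ii) There is $\alpha_1>\alpha_c$ such that, for $\alpha_c<\alpha<\alpha_1$,
equation (\ref{eq_BDG}) has a continuous positive equilibrium $\cM(v)$ with mean
velocity $m=\int v\cM(v)\,dv>0$. The circle $\cO=\{\cM(w\,\cdot):w\in\Sp\}$ is
stable. For all small $b\ne0$, the solution with datum $1+b\,\mathrm{Re}\,v$ is
bounded and converges to $\cO$.
\end{proposition}

\pf{Proof} {\em Step 1. We have $\omega_k\le-c\alpha<0$ for $|k|\ge2$.} The bracket in
$\omega_2$ is $-\frac23\gamma_2-\frac{14}{15}$. For $k\ge4$, the bracket is at most
$\frac23-\frac{62}{63}$. For $k=3$, it is $-\gamma_3-\frac{34}{35}$. Integrating the
inequality $4y^3-3y\ge-\frac{22}{27}+\frac73(y-\frac23)$ against $g$, with
$y=\mathrm{Re}\,w$, gives $\gamma_3\ge-\frac{22}{27}$. So this bracket is negative too.

{\em Step 2. Ancient solutions uniformly close to $1$ are space-homogeneous.} First
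let $\alpha\le\alpha_c$. Let $\Pi$ be the projection of $L^2(\Sp)$ on the modes
$|k|\le1$. For $q\in2\pi\mathbb Z^2\setminus\{0\}$, the operator
$\int_0^1e^{itq\cdot v}\Pi e^{-itq\cdot v}dt$ is compact and nonnegative. Its norm is
less than one. Otherwise there would be $\phi\ne0$ with $(q\cdot v)^j\phi$ in the
range of $\Pi$ for all $j$, which is impossible. Its Hilbert--Schmidt norm tends to
zero as $|q|\to\infty$. Hence, uniformly in $q$,
$$\int_0^1\|(1-\Pi)e^{-itq\cdot v}\phi\|^2dt\ge c\|\phi\|^2 .$$
Let $\dot\phi=(\cL-iq\cdot v)\phi$ and
$D=-\int_0^1\langle\cL\phi,\phi\rangle\,dt=\frac12(\|\phi(0)\|^2-\|\phi(1)\|^2)$.
By Step 1, $\int_0^1\|(1-\Pi)\phi\|^2dt\le CD$. By Duhamel's formula,
$\|\phi(t)-e^{-itq\cdot v}\phi(0)\|^2\le CD$ for $t\le1$. Therefore
$D\ge c\|\phi(0)\|^2$. So the semigroup of $\cL-v\cdot\nabla_x$ decays exponentially
on the $L^2$ functions with zero spatial mean.

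If $u$ is ancient, the difference $u(t,x+y,v)-u(t,x,v)$ has zero spatial mean. It
solves the linearized equation up to a perturbation of norm $O(\|u-1\|_\infty)$ on
$L^2$. Being bounded for $t\le0$, it vanishes. For $\alpha$ slightly above $\alpha_c$,
we linearize at $\alpha_c$ and add a perturbation of norm $O(\alpha-\alpha_c)$.

{\em Step 3. The homogeneous equation.} If $\alpha<\alpha_c$, then $\omega_k\le-c$
for all $k\ne0$. Small homogeneous perturbations of $1$ decay exponentially in
$L^2$, which proves (i).

Equation (\ref{eq_Fourier}) is a smooth differential equation in $L^2(\Sp)$ which
commutes with rotations and reflections. At $\alpha_c$, its only critical modes are
$k=\pm1$. We apply the center manifold theorem \cite[Ch.~2]{HI} for $(f,\alpha)$
near $(1,\alpha_c)$. It gives a locally invariant, equivariant graph over $a_1$, of
any prescribed finite smoothness. The distance of a solution to this graph decays
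exponentially as long as the solution stays near $1$. By symmetry, the reduced
equation is $\dot a_1=a_1F(|a_1|^2,\alpha)$ with $F$ real and $F(0,\alpha)=\omega_1$.
To leading order, (\ref{eq_Fourier}) gives
$$\dot a_1=\omega_1a_1-\tfrac{8\alpha}{\pi}(\gamma_1-\tfrac25)a_2a_1^*,\qquad
\dot a_2=\omega_2a_2+\tfrac{8\alpha}{\pi}(\gamma_2+\tfrac13)a_1^2 .$$
Hence $\partial_1F(0,\alpha_c)=-\xi$, where
\begin{equation}
\xi=\Big(\frac{8\alpha_c}{\pi}\Big)^2\,
\frac{(\gamma_1-\frac25)(\gamma_2+\frac13)}{|\omega_2|}.
\label{eq_xi}
\end{equation}
This is positive because $\gamma_2\ge2\gamma_1^2-1>-\frac19$. So, for $\alpha$
slightly above $\alpha_c$, there is a circle of equilibria $|a_1|=m$ with
$m^2\sim\omega_1/\xi$. It attracts all the small nonzero orbits on the graph. The
identity $\cM=\Gamma(\cM)/(\lambda+\nu(\cM))$ shows that these equilibria are
continuous, positive and uniformly close to $1$.

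An ancient solution near $\cO$ is homogeneous by Step 2. It therefore lies on the
graph, and hence on $\cO$. Finally, the local stable manifold of $1$ is tangent to
$\{a_1=0\}$, so it does not contain $1+b\,\mathrm{Re}\,v$ for small $b\ne0$. The
corresponding solution leaves a fixed small neighborhood of $1$ after a time which
tends to infinity as $b\to0$. It is then arbitrarily close to the graph, and so it
converges to $\cO$ in $L^2$. It is bounded because $\Gamma$ is bounded on
homogeneous probability densities. \qed

\subsection{Consequences for the particle system}

\begin{theorem}
\label{thm_flock}
Assume Hypothesis \ref{hyp} and $\gamma_1>2/3$.

\noindent
(i) If $\alpha<\alpha_c$ and $\|f_0-1\|_\infty$ is small enough, then
(\ref{eq_uniform}) holds for all $\delta$ and $K$, and $f(t)\to1$.

\noindent
(ii) Let $\alpha_c<\alpha<\alpha_1$. Suppose that $f_0$ is close enough to $\cO$ in
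$L^\infty$, or that $f_0=1+b\,\mathrm{Re}\,v$ with $b\neq0$ small. For every
$\delta>0$ there is $T$ such that, for every $K$, w.o.p.,
$$d(\mu^N_t,\cO)\le\delta\quad\mbox{and}\quad
\bigg|\,\Big|\frac1N\sum_iv_i(t)\Big|-m\bigg|\le\delta
\qquad\mbox{for all }t\in[T,N^K].$$
\end{theorem}

\pf{Proof} By Proposition \ref{prop_stable} and Lemma \ref{lem_compact}(iii), the
solution $f$ is bounded and converges to the stable set $\{1\}$ or $\cO$. We apply
Theorems \ref{thm_finite} and \ref{thm_long}. \qed

Since the flock may point in any direction, chaos is not propagated at large times.

\begin{theorem}
\label{thm_loss}
Let $\alpha_c<\alpha<\alpha_1$, and let $T_N\to\infty$. There are $1$-chaotic
initial laws such that, for every $K$ and uniformly in $t\in[T_N,N^K]$,
$$\E\,v_1(t)\to0,\qquad\E\,[v_1(t)\cdot v_2(t)]\to m^2>0 .$$
In particular, $F_{N,2}(t)-F_{N,1}(t)^{\otimes2}$ does not tend to zero at these times.
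\end{theorem}

\pf{Proof} Take the initial law
$\frac12[(1+b_N\mathrm{Re}\,v)^{\otimes N}+(1-b_N\mathrm{Re}\,v)^{\otimes N}]$, which
is $1$-chaotic if $b_N\to0$. The first limit follows from the symmetry
$(x,v)\mapsto(-x,-v)$. For the second, we apply Theorem \ref{thm_flock}(ii) with
$b=\pm1/j$, $\delta=1/j$ and $K=j$. We then let $j=1/b_N$ tend to infinity slowly
enough, and use exchangeability. \qed

\section{Conclusion}
\label{sec_conclusion}

We have derived the BDG equation from the particle system for which it was proposed,
and shown that its stable attractors describe this system on all polynomial time
scales. This yields long-lived flocks of particles which interact only by contact.

The method gives no rate of convergence. For this reason, it does not resolve the
fluctuations which should trigger flocking from exactly uniform independent data, or
make the direction of a flock diffuse. The invariant measure at fixed $N$ is also
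outside its range.

\appendix
\section{Appendix A. Estimates on the particle system}

\subsection{Preliminaries}

\noindent{\bf Rays.} Each time a particle receives a velocity $v$, we also draw the
exponential waiting time $\tau$ of its next tumble. This defines a {\em ray}
$\ell=(p,v,\tau)$, whose {\em source} $p=(s,x)$ is the current time and position.
We write $\ell(t)=x+(t-s)v$ and call $t-s$ the {\em age}. The ray exists for
$s\le t\le s_++\tau$, where $s_+=\max(s,0)$, even if a collision ends the actual
flight earlier. The initial flights are extended backwards to independent times $s$,
uniform on $[-2,-1]$. Thus $(s,x,v)$ has density $f_0(x-sv,v)$ for these
{\em initial} rays. No event takes place at negative times. We condition each
$\tau$ on $\tau\le\log^2N$. Only polynomially many rays will be used, so w.o.p.\
this does not change the process.

We number the rays $\ell_1,\ell_2,\dots$ in order of birth, and `earlier' refers to
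this numbering. Let $\cF_a$ be generated by the initial sources and
$\ell_1,\dots,\ell_a$. Let $\pi_a$ be the law of $\ell_a$ given $\cF_{a-1}$. Under
$\pi_a$, the source $p_a$ is fixed, $v$ and $\tau$ are independent, and the density
$g_a$ of $v$ belongs to a fixed compact set of positive continuous functions.

The {\em parent} of an event is the tumbling ray, or the later of the two colliding
rays. The event is located where the flight of its parent ends. A ray is the parent
of at most one event.

We lift everything periodically to $\R\times\R^2$. We use the norm
$\|(t,x)\|=|t|+|x|$, with closed balls $B(z,R)$. A trajectory of unit speed which
leaves such a ball never returns to it. We denote by $S(z,R)$ the number of sources
in $B(z,R)$. A ray has $O(\log^4N)$ lifts passing within unit distance of a given
point or lifted ray.

\medskip\noindent{\bf Scales and stopping rule.} Set $\kappa=10^{-3}$ and
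\begin{gather*}
r_j=N^{-1+j\kappa/4}\quad(1\le j\le4),\qquad R_0=N^{-4\kappa},\qquad
h_0=N^{-2\kappa},\qquad V=NR_0^3,\\
L=e^{\sqrt{\log N}},\qquad k_0=\lfloor\log\log N\rfloor,\qquad
\Psi(R)=L\,(R/r_4)^{1-\kappa}.
\end{gather*}
Note that $\Psi(R)\ge N^{1-2\kappa}R$ for $R\le1$. Given a large constant $M$,
consider the bounds
\begin{align}
S(z,R_0)&\le MV&&\mbox{for all }z,\tag{H1}\\
S(z,R)&\le\Psi(R)&&\mbox{for all }z\mbox{ and }r_4\le R\le R_0.\tag{H2}
\end{align}
W.o.p., every ball of radius $R\le1$ contains at most $C(NR^3+\log^2N)$ initial
sources, so both bounds hold at time zero. We stop the process at time $N^K$, or
just after the first event which violates (H1) or (H2) if that comes first.
{\em From now on, only the rays born up to this stop are considered.} They satisfy
(H1) and (H2) up to an additive constant $2$. Whether $\ell_a$ is one of them is
decided by $\cF_{a-1}$. Constants $C,c$ are independent of $M$, constants $C_M$ may
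depend on it, and $N$ is large.

\medskip\noindent{\bf Martingale bounds.} If $X_a\in[0,D]$ is adapted, then
$\exp\big(D^{-1}\sum_{a\le n}(X_a-2\E[X_a|\cF_{a-1}])\big)$ is a supermartingale.
So, w.o.p., for all $n$,
\begin{equation}
\sum_{a\le n}X_a\le2\sum_{a\le n}\E[X_a|\cF_{a-1}]+D\log^2N .
\label{eq_mart}
\end{equation}
If $X_a\in\{0,1\}$, conditioning at the successive ones gives
\begin{equation}
\mathbb P\Big(\sum X_a\ge k_0,\ \sum\E[X_a|\cF_{a-1}]\le N^{-c}\Big)\le N^{-ck_0}.
\label{eq_rare}
\end{equation}
Both bounds survive a union over polynomially many choices of parameters. To make an
upper bound uniform in a point, a radius or a ray, we round this parameter to a grid
of mesh $N^{-10}$ and relax the thresholds by a factor $2$. We do so without further
comment, and the estimates below are uniform in this sense.

\medskip\noindent{\bf Geometric bounds.} For $z=(t,y)$ and $p=(s,x)$, define the weight
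$$w(p;z,R)=\frac{R\,e^{-\lambda|t-s|}}{|t-s|+R}\;
\mathbf 1\big\{s\le t+R,\ \big||y-x|-|t-s|\big|\le R\big\},$$
and let $W(z,R)$ be its sum over all lifted sources. For $R\le1$, a ray drawn from
$p$ meets $B(z,R)$ with probability at most $Cw$. Its tumble point lies in $B(z,R)$
with probability at most $CRw$.

Next, fix a lifted ray $\ell'$ and put $\rho=|\ell'(s)-x|$. For $r\le A$, a ray drawn
from $p$ comes within distance $r$ of $\ell'$, at an age at least $A$, with
probability at most
\begin{equation}
C\min\Big(\frac r\rho,\frac{\rho+r}A\Big)\le C\sqrt{r/A}.
\label{eq_aim}
\end{equation}
Indeed, we need $|v-v'|\le(\rho+r)/A$. If $\rho\ge2r$, the direction of $v-v'$ must
also lie in an arc of length $Cr/\rho$, and this direction turns at half the speed
of $v$.

\begin{lemma}
\label{lem_basic}
(i) Let $r_4\le A\le R_0$ and $R\le2A$. The sources with $t-s\ge R_0$ contribute at
most $C_MNRR_0$ to $W(z,R)$. Those with $t-s\ge A/2$ contribute at most $CR\Psi(A)/A$.

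\noindent
(ii) W.o.p., at most $C\Psi(R)$ lifted rays meet $B(z,R)$, for $r_4\le R\le3R_0$.

\noindent
(iii) Let $\varepsilon\le r\le A\le R_0$. W.o.p., for all $b$, the probability given
$\cF_{b-1}$ that $\ell_b$ comes within distance $r$ of an earlier ray, at an age in
$[A,R_0]$, is at most $CL(\sqrt{r/A}+r/r_4)$.
\end{lemma}

\pf{Proof} (i) Group the sources according to $t-s\in[A',2A']$, with $A'$ dyadic.
If $A'\ge R_0$, they lie in the $CR_0$-neighborhood of a piece of cone, which has
volume $CA'^2R_0$. By (H1), they contribute $C_MNRR_0A'e^{-\lambda A'}$. If
$A'\le R_0$, they contribute $CR\Psi(A')/A'$ by (H2). We sum over $A'$ and note that
$NR_0\ll\Psi(A)/A$.

(ii) By (i) and (H2), $W(z,R)\le C\Psi(R)$ for $R\le R_0$. We apply (\ref{eq_mart}),
and cover larger balls by smaller ones.

(iii) Only rays with $\rho\le3R_0$ matter. By (ii) and (\ref{eq_aim}), those with
$\rho\le r_4$ contribute $CL\sqrt{r/A}$. The others contribute
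$C\sum r\Psi(R)/R\le CLr/r_4$, the sum being over dyadic $R\ge r_4$. \qed

We call {\em rebound} a collision whose parent has age less than $r_1$. All other
events are {\em seeds}. A ray is {\em short} if $\tau\le R_0$, or if it comes within
distance $\varepsilon$ of an earlier ray at an age in $[r_1,R_0]$. A ray which is the
parent of a seed at an age at most $R_0$ is short. By Lemma \ref{lem_basic}(iii),
w.o.p.,
\begin{equation}
\mathbb P(\ell_b\mbox{ is short}\mid\cF_{b-1})\le N^{-\kappa/9}.
\label{eq_short}
\end{equation}

\subsection{Cascades of collisions}

We first show that a few particles cannot collide very often among themselves.

\begin{lemma}
\label{lem_escape}
Let $k=2k_0^2$, and let $B$ be a fixed ball of radius at most $r_4$ in $\{t>-1\}$.
W.o.p., the following implication holds. Suppose that the sources in $B$ belong to at
most $k$ particles, that at most $k$ of these sources come from tumbles, and that
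every collision with one source in $B$ has both sources in $B$. Then $B$ contains at
most $\sqrt L$ sources.
\end{lemma}

\pf{Proof} We assign a predictable target arc to each velocity drawn in $B$. Number
the particles in order of appearance in $B$; beyond the $k$-th, the targets are
arbitrary. Let $I_1,\dots,I_k$ be the arcs of length $1/k$ centered at the $k$-th roots
of unity. Put $\delta=c_0k^{-4}$ with $c_0$ small, and cut time into periods of
length $\varepsilon\delta/100$.

At the first draw of particle $i$ in $B$ during a period, we choose an arc
$I_i'\subset I_i$ of length $\delta$. It is the target of all draws of $i$ in this
period. We impose one condition for each particle $j$ whose arc $I'_j$ is already
chosen in this period and which is at distance at least $\varepsilon/2$. If $n$ is the
current unit vector from $j$ to $i$, the condition is
\begin{equation}
|(v-v')\cdot n|\ge\delta\qquad\mbox{for all }v\in I'_i,\ v'\in I'_j .
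\label{eq_sign}
\end{equation}
Each $j$ excludes a set of centers of length $C\sqrt\delta$, so a choice is possible.

Split the draws in $B$ into consecutive blocks of $k^8$. Under the assumptions of the
lemma, no complete block can hit all its targets. To see this, consider the collisions
of a pair $i,j$ whose two draws belong to such a block. Between the first and the last
of them, both particles stay in $B$, so their velocities stay in $I_i$ and $I_j$. The
relative velocity then has a component at least $3/k$ in a fixed direction. Hence these
collisions take place within a time $k\varepsilon$.

Moreover, at most one of them takes place in each period. Indeed, $n$ varies by less
than $\delta/10$ during a period which contains a collision of the pair. After this
collision, (\ref{eq_sign}) makes $|x_i-x_j|$ strictly monotone. The block therefore has
at most $k+2+k^2(100k/\delta+2)<k^8$ draws, a contradiction.

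Each draw hits its target with conditional probability at least $c\delta$. So, w.o.p.,
fewer than $(c\delta)^{-k^8}\log^2N$ successive complete blocks contain a miss. The
resulting bound on the number of sources is $\exp((\log\log N)^C)\le\sqrt L$. \qed

\begin{lemma}
\label{lem_cascade}
W.o.p., every non-initial source is within distance $r_2$ of a seed, and every ball of
radius $r_2$ contains at most $\sqrt L$ non-initial sources.
\end{lemma}

\pf{Proof} From a rebound, go back to the event at which its parent was born, and
iterate. Each step moves by at most $3r_1$ and reaches a new event. By (H2), we reach a
seed in at most $CL$ steps. Since $Lr_1\ll r_2$, the first claim follows.

Fix $z$ on the grid. The ball $B(z,2r_3)$ contains at most $2k_0$ seeds, by two
applications of (\ref{eq_rare}). The parents of age at least $r_4$ are rays meeting the
ball, from sources of total weight $CLr_3/r_4$. The other parents are short rays born
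in $B(z,3r_4)$, and the corresponding sum of conditional probabilities is
$CLN^{-\kappa/9}$.

Likewise, every ball of radius $r_2$ is met by at most $k_0$ rays of age at least
$r_3/L$. Here the sum of conditional probabilities is at most
$CL^2r_2/r_3+CLr_2/r_4$.

The non-initial sources in $B(z,3r_3/2)$ are covered by $2k_0$ balls of radius $r_2$.
So there is a radius $R=r_3(1+j/L)$, with $j\le L/4$ a positive integer, such that no
such source is within distance $r_3/L$ of the boundary of $B=B(z,R)$. A particle reaches
its first source in $B$ along a ray born outside $B$. This ray has age at least $r_3/L$
and meets one of the $2k_0$ small balls. Hence at most $2k_0^2$ particles have sources
in $B$. Lemma \ref{lem_escape}, with a union bound over $z$ and $j$, gives the second
claim. \qed

\begin{proposition}
\label{prop_H2}
W.o.p., (H2) is not violated.
\end{proposition}

\pf{Proof} Let $r_4\le R\le R_0$ and $A=RN^{\kappa/20}$. If $A>R_0$, then
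$\Psi(R)\ge N^{1-7\kappa}\gg V$, and (H1) suffices.

Otherwise, we count the seeds in $B(z,2R)$ by (\ref{eq_mart}). For parents of age at
least $A$, Lemma \ref{lem_basic}(i) gives the weight
$CR\Psi(A)/A=CN^{-\kappa^2/20}\Psi(R)$. The other parents are short and born in
$B(z,4A)$. By (H2) and (\ref{eq_short}), they contribute
$CN^{\kappa/20-\kappa/9}\Psi(R)$. There are thus at most $N^{-c}\Psi(R)+C\log^2N$
seeds. We multiply by $\sqrt L$, using Lemma \ref{lem_cascade}, and add the initial
sources. Since $\Psi(R)\ge L$, we get $S(z,R)=o(\Psi(R))$. \qed

\subsection{A replacement lemma}

Let $r\ge\varepsilon$ and $h\le1$ satisfy $r\le h^2/100$. Two rays are {\em linked} if
they are within distance $r$ at a time when both ages, and also $|v-v'|$, are at least
$h$. When an argument of a function of rays is replaced by a law $\pi$, we mean that it
is integrated against $\pi$, independently of the other arguments.

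\begin{lemma}
\label{lem_replace}
Fix a tree on $\{1,\dots,k\}$, and put $D=LNr/h^2$. Let $H$ be a deterministic function
of $k$ rays, with $|H|\le1$ and Lipschitz constant at most a power of $N$. Suppose that
$H$ vanishes unless the two rays of every edge are linked and all the birth times lie
in a given interval of length $\log^3N$. Then, w.o.p., for all $n$,
$$\bigg|\sum_{a_1,\dots,a_k\le n\ \mathrm{distinct}}
\big[H(\ell_{a_1},\dots,\ell_{a_k})-H(\pi_{a_1},\dots,\pi_{a_k})\big]\bigg|
\le N^{1/2}D^k .$$
\end{lemma}

\pf{Proof} By (H1), at most $N_1=C_MN\log^3N$ rays are born in the interval. A link
forces $\rho\ge h^2/2$ in (\ref{eq_aim}). So a ray drawn from any source is linked to
any given ray with probability at most $C(r/h^2)\log^4N\le D/N$. By (\ref{eq_mart}),
w.o.p.\ every possible ray is linked to at most $D$ of the rays born in the interval.
We stop when this degree bound fails.

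It suffices to treat $a_1<\dots<a_k$. We replace $\ell_{a_j}$ by $\pi_{a_j}$ for
$j=k,\dots,1$ in turn. At step $j$, the laws $\pi_{a_{j+1}},\dots,\pi_{a_k}$ depend on
the future. We therefore first substitute a deterministic $(k-j)$-tuple $\varpi$ of
admissible laws for them. Then
$$Y_i(\varpi)=\sum_{a_1<\dots<a_j\le i}
\big[H(\ell_{a_1},\dots,\ell_{a_{j-1}},\ell_{a_j},\varpi)
-H(\ell_{a_1},\dots,\ell_{a_{j-1}},\pi_{a_j},\varpi)\big]$$
is a martingale in $i$. To bound its increments, root the tree at $j$ and remove the
leaves one at a time. A summed vertex gives a factor $D$, and an integrated vertex a
factor $D/N$. So the increments are at most $2D^{k-1}N^{j-k}$. They vanish outside a
predictable set of at most $N_1$ indices. By Azuma's inequality, w.o.p.,
$$\sup_i|Y_i(\varpi)|\le D^{k-1}N^{j-k}N_1^{1/2}\log N .$$

A non-initial law is described by a source and a rotation of $g$ or $g_0$, and $Y_i$ is
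Lipschitz in these parameters with a polynomial constant. The $N$ initial laws are
$\cF_0$-measurable. A union bound over a fine enough polynomial grid makes the estimate
uniform in $\varpi$, up to a factor $2$. We may now take
$\varpi=(\pi_{a_{j+1}},\dots,\pi_{a_k})$ and $i=a_{j+1}-1$, or $i=n$ if $j=k$. Summing over
at most $N_1^{k-j}$ tuples gives $N^{1/2}D^{k-1}$ times a power of $\log N$. Since
$D\ge\alpha L$, the lemma follows. \qed

\subsection{Counting the collisions}

In this section we fix $z$ and put $B=B(z,3R_0)$ and $W=W(z,10R_0)$. By (H1), as in
Lemma \ref{lem_basic}(i), we have $W\le C_MNR_0^2$. The same volume count shows that,
for $h_0\le h\le1$, each of the following sets of sources contributes at most
\begin{equation}
C_MhNR_0^2
\label{eq_sector}
\end{equation}
to $W$: the sources with $t-s\le2h$, and the sources with $t-s\ge h/2$ which are seen
from $z$ within a given angle of size $Ch$.

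Two rays have an {\em $r$-encounter} if they are within distance $r$ at a time when one
of them is in $B$ and both have age at least $R_0$. The encounter is
{\em $h$-degenerate} if one of the ages, or $|v-v'|$, is less than $h$.

\begin{lemma}
\label{lem_pairs}
Let $\varepsilon\le r\le r_4$ and $h_0\le h\le1$. W.o.p., at most $CrW^2/R_0+N^{3/4}$
rays have an $r$-encounter with an earlier ray. At most $C_MhNrV+N^{3/4}$ rays have an
$h$-degenerate one.
\end{lemma}

\pf{Proof} Only $N^{1+o(1)}$ lifted sources can send a ray near $B$. We first discard
the encounters with $|v-v'|\le N^{-3/4}$. For these, the earlier ray passes within
$N^{-3/4}\log^3N$ of the source of the later one. By Lemma \ref{lem_basic}(ii), each
source has at most $N^{1/4}$ such rays. The conditional probability is thus
$O(N^{-1/2})$, and we discard $N^{1/2+o(1)}$ rays.

For the remaining encounters we apply (\ref{eq_mart}) twice. The first application is
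to the indicator that a ray has an encounter with an earlier one. It gives the bound
$C\sum_p\sum_ae(\ell_a,p)+\log^2N$. Here $p$ runs over the lifted sources, and
$e(\ell,p)$ is the probability that a ray from $p$ with uniform direction has an
encounter with a lift of $\ell$. By (\ref{eq_aim}), $e\le N^{o(1)}\sqrt{r/R_0}$. The
second application is to $\sum_ae(\ell_a,p)$, uniformly in $p$. The additive errors
total $N^{1+o(1)}\sqrt{r_4/R_0}\ll N^{3/4}$. We are left with $C\sum_{p,p'}P(p,p')$,
where $P(p,p')$ is the probability of an encounter, with relaxed thresholds, between
independent rays from $p$ and $p'$.

Since $|v-v'|\ge N^{-3/4}/2$, the distance between the two rays decreases through $3r$
at most $CrN^{3/4}\ll R_0$ before the encounter. This entry takes place in
$B'=B(z,8R_0)$, at ages at least $R_0/4$. Put $\phi_p(t,y)=|y-x|-(t-s)$. By the coarea
formula, the expected number of such entries is at most
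$$Cr\int_{\Sp}dn\int_{B'}|v-v'|\,
\frac{e^{-\lambda(t-s)}\delta(\phi_p)}{t-s}\,
\frac{e^{-\lambda(t-s')}\delta(\phi_{p'+(0,3rn)})}{t-s'}\,dt\,dy ,$$
where the integral is restricted to these ages. The gradients of the two functions
$\phi$ are $(-1,v)$ and $(-1,v')$, and their vector product has length at least
$|v-v'|$. The two cones intersect in a plane conic, whose length in $B'$ is at most
$CR_0$. Hence
\begin{equation}
P(p,p')\le C\,\frac r{R_0}\,w(p;z,10R_0)\,w(p';z,10R_0).
\label{eq_pair}
\end{equation}
Summing gives the first claim. In a degenerate encounter, either one age is at most
$Ch$, or the two sources are seen from $z$ within an angle $C(h+R_0/h)\le Ch$ of each
other. The second claim thus follows from (\ref{eq_sector}). \qed

\begin{lemma}
\label{lem_rebound}
W.o.p., $B(z,2R_0)$ contains at most $N^{-c}V$ rebounds.
\end{lemma}

\pf{Proof} Call a set {\em negligible} if it has at most $N^{-c}V$ elements, for some
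$c>0$. By (H2), a ball of radius $r_4$ contains at most $CL$ events, so we may lose
factors of $L$ freely. Call a rebound {\em leading} if no earlier rebound lies within
distance $4r_3$. Every rebound is within $CLr_3\ll r_4$ of a leading one. It is therefore
enough to count the leading rebounds.

A seed is {\em good} if its incoming rays have ages at least $h_0$ and, in the case of a
collision, $|v-v'|\ge h_0$. The other seeds in $B$ form a negligible set. For parents of
age at most $R_0$, this follows from (\ref{eq_short}) and (H1). For the remaining
collisions, it follows from Lemma \ref{lem_pairs}. For tumbles, (\ref{eq_sector}) gives
the bound $C_Mh_0V$. So we may assume that all the seeds within $4r_3$ of our leading
rebound are good.

The parent of this rebound was born at a seed $e_1$ within distance $3r_1$. Its partner
was not born at $e_1$, since two rays which start at distance $\varepsilon$ cannot enter
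that distance again before winding around the torus. If the partner has age at least
$r_3$, we call it $\ell$ and put $e=e_1$. Otherwise, it was born at a second seed $e_2$
within $3r_3$ of the rebound. We then let $e$ be the earlier of $e_1,e_2$, and $\ell$ an
incoming ray of the later one.

In both cases, $e$ is a good seed, $\ell$ is not one of its incoming rays, and the flight
of $\ell$ ends within $5r_3$ of $e$. Each of these rays thus accounts for at most $CL$
rebounds. At the time of $e$, one of three cases occurs.

\begin{itemize}
\item[-] The age of $\ell$ is in $[r_3/2,R_0]$, and $\ell$ is within $4r_1$ of the incoming
rays of $e$. These rays are earlier than $\ell$. By Lemma \ref{lem_basic}(iii) and (H1),
there are at most $C_MLN^{-\kappa/4}V$ such rays $\ell$.

\item[-] The ray $\ell$ has an $h_0$-degenerate $10r_3$-encounter with an incoming ray of
$e$. By Lemma \ref{lem_pairs}, there are at most $C_Mh_0Nr_3V+N^{3/4}$ choices for the
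later of the two rays, and $h_0Nr_3\le N^{-\kappa}$.

\item[-] The ray $\ell$ is within $10r_3$ of the incoming rays, and all the ages and
relative speeds are at least $h_0$. We majorize the indicator of this configuration of
two or three rays by a Lipschitz function, relaxing the thresholds by a factor $2$. We
apply Lemma \ref{lem_replace} with $D\le N^{5\kappa}$, so that the error is below
$N^{3/4}$. The rays are now independent. The incoming rays of $e$ contribute $C_MV$, by
(\ref{eq_pair}) for a collision and by the bound $CR_0W$ for a tumble. Given them, $\ell$
must meet a fixed ball of radius $C\varepsilon/h_0$ at an age at least $h_0/2$. By Lemma
\ref{lem_basic}(i), this gives a factor $C_MN(\varepsilon/h_0)R_0=C_Mh_0$.
\end{itemize}

All three contributions are negligible. \qed

\begin{proposition}
\label{prop_count}
W.o.p., for all $z$,
\begin{equation}
\frac{S(z,R_0)}{V}\le C\Big(1+\frac{W(z,10R_0)}{NR_0^2}\Big)^2,
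\label{eq_quadratic}
\end{equation}
where $C$ is independent of $M$. Moreover, in each unit time interval and for all
$\eta\in(0,1)$ and $j\ge1$:

\noindent
(i) at most $(C_M\eta+o(1))N$ collisions have an incoming age or a relative speed less
than $\eta$;

\noindent
(ii) at most $(C_Me^{-\lambda j/2}+o(1))N$ of the existing rays have $\tau>j$.
\end{proposition}

\pf{Proof} The rebounds, and the seeds whose parent has age at most $R_0$, contribute
$o(V)$ to $S(z,R_0)$. The other collisions contribute $C\varepsilon W^2/R_0+o(V)$, by
Lemma \ref{lem_pairs}. The tumbles contribute $CR_0W+o(V)$, and the initial sources $CV$.
This gives (\ref{eq_quadratic}). For (i), we use the degenerate case of Lemma
\ref{lem_pairs} with $h=\max(\eta,h_0)$ and sum over $CR_0^{-3}$ balls. For (ii), we
apply (\ref{eq_mart}) to the at most $C_MN$ rays born in each previous unit interval. \qed

\section{Appendix B. Proof of the limit theorems}

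\subsection{Compactness for the kinetic equation}

For a bounded function $e$ on $\R\times\Tt$, put
$$\cT_ve(z)=\int_0^\infty e^{-\lambda r}e(z-r(1,v))\,dr,\qquad\cT e=\int\cT_ve\,dv .$$

\begin{lemma}
\label{lem_average}
(i) If $F_n(z,v)$ is uniformly bounded and tends to $0$ weakly-$*$, and if
$\phi\in L^\infty(\Sp)$, then $\int\phi(v)\cT_vF_n(\cdot,v)\,dv\to0$ in
$L^1_{\mathrm{loc}}$.

\noindent
(ii) If $e_n$ is uniformly bounded and tends to $0$ in $L^1_{\mathrm{loc}}$, then
$\cT_v\cT e_n\to0$ locally uniformly in $z$ and uniformly in $v$.
\end{lemma}

\pf{Proof} Part (i) is velocity averaging \cite{GLPS}. After a cutoff in time, it follows
from Plancherel's theorem, because $\int|\lambda+i(\omega+q\cdot v)|^{-2}dv\to0$ as
$|(\omega,q)|\to\infty$. For (ii), the Jacobian of
$(r,r',v')\mapsto r(1,v)+r'(1,v')$ is proportional to $r'(1-v\cdot v')$, which is nonzero
almost everywhere. So $\cT_v\cT$ is the convolution with a function in $L^1(\R^3)$.
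Changing $v$ only rotates this function. \qed

\begin{lemma}
\label{lem_compact}
(i) Let $u_n$ be uniformly bounded solutions on $[-t_n,0]$, with $t_n\to\infty$. A
subsequence converges in $L^\infty$, locally uniformly in $t\le0$, to an ancient solution.

\noindent
(ii) Let $\cA$ be stable. For each $C_*$ there is $\delta_0>0$ such that every ancient
solution with $u\le C_*$ and $\sup_td(u(t),\cA)\le\delta_0$ stays in $\cA$.

\noindent
(iii) If a stable set consists of homogeneous equilibria, then the solutions which start
close enough to it in $L^\infty$ are bounded on $[0,\infty)$ and converge to it.
\end{lemma}

\pf{Proof} (i) Let $u$ be a weak-$*$ limit. By Lemma \ref{lem_average}(i), the velocity
averages converge in $L^1_{\mathrm{loc}}$. The kernels of $\nu$ and $\Gamma$ can be
approximated in $L^1$ by finite sums of tensor products, uniformly in $v$. Hence
$$e_n=\sup_v\big(|\Gamma(u_n)-\Gamma(u)|+|\nu(u_n)-\nu(u)|\big)\to0
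\quad\mbox{in }L^1_{\mathrm{loc}},$$
and $u$ is a solution. Duhamel's formula gives $|u_n-u|\le C\cT_ve_n+o(1)$, where $o(1)$
is bounded and tends to zero locally uniformly. Since $e_n\le C\int|u_n-u|\,dv$, we get
$|u_n-u|\le C\cT_v\cT e_n+o(1)$. We conclude by Lemma \ref{lem_average}(ii).

(ii) Otherwise there are ancient solutions $u_n\le C_*$, with
$\sup_td(u_n(t),\cA)\to0$, which do not stay in $\cA$. Let $r$ be as in Definition
\ref{def_stable}. After a time shift, $u_n(0)$ is at $L^\infty$ distance more than $r$
from $\cA$. By (i), a subsequence of $u_n(0)$ converges in $L^\infty$. Its limit lies in
$\cA$, a contradiction.

(iii) Suppose that solutions whose data tend to the set first reach the distance $r$ at
times $t_n$. By continuous dependence, $t_n\to\infty$. Then (i) gives an ancient solution
which contradicts Definition \ref{def_stable}. So nearby solutions stay within distance
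$r$. Applying (i) to their time translates gives the convergence. \qed

\subsection{The graph of crossings}

Let $\Omega_N$ be the event on which the estimates of Appendix A hold. We also require
on $\Omega_N$ the law of large numbers for the initial rays, and the conclusion of Lemma
\ref{lem_replace} for the test functions used below and their integer time translates.
Countably many test functions suffice. If the number of those required grows slowly
enough with $N$, then $\Omega_N$ still holds w.o.p. The rest of the proof is deterministic.

Take a sequence of outcomes in $\Omega_N$, with $N\to\infty$, and times $t_N$ not beyond
the stop. We keep only the rays born up to $t_N$, and we extract subsequences freely. If
$t_N$ is bounded, we put $t_0=0$. If $t_N\to\infty$, we shift time by
$\lfloor t_N\rfloor$ and put $t_0=-\infty$. In both cases $t_N\to t_\infty<\infty$ after
the shift, and $s_+$ now means $\max(s,t_0)$.

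\begin{proposition}
\label{prop_limit}
There is a solution $u\le C_M$ of (\ref{eq_BDG}) between the times $t_0$ and $t_\infty$,
with datum $f_0$ if $t_0=0$, such that $\mu^N_{t}\to u(t)$ for $t<t_\infty$ and
$\mu^N_{t_N}\to u(t_\infty)$. The empirical measure of the non-initial sources, normalized
by $N$, converges vaguely to the density $\mathbf 1_{t_0<t<t_\infty}\int\Gamma(u)\,dv$.
\end{proposition}

The proof takes this section and the next. We may assume that
$N^{-1}\sum_a\delta_{(p_a,g_a)}$ converges vaguely. By (H1),
$$\frac1N\sum_a\pi_a\to\Lambda(d\ell)=G(s,x,v)\,ds\,dx\,dv\;\lambda e^{-\lambda\tau}d\tau,
\qquad0\le G\le C_M .$$
If $t_0=0$, then $G=\mathbf 1_{[-2,-1]}(s)f_0(x-sv,v)$ for $s<0$. Let
$I_\ell=(s_+,s_++\tau)$. We define the intensity of the rays $\ell'$ which cross $\ell$ at
time $\sigma$ by
$$\cK(\ell;d\sigma,d\ell')=2\alpha|v-v'|\,\mathbf 1_{\sigma\in I_\ell\cap I_{\ell'}}\,
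G(s',x',v')\,d\sigma\,ds'\,dv'\,\lambda e^{-\lambda\tau'}d\tau',$$
where $x'=\ell(\sigma)-(\sigma-s')v'$. Its mass per unit time $\sigma$ is at most $C_M$.

Fix a small $\eta>0$. We form a graph whose vertices are the rays on the torus. We draw an
edge, marked $\sigma$, each time the distance between two rays decreases through
$\varepsilon$ at a time $\sigma\in I_\ell\cap I_{\ell'}$. We keep this edge only if both
ages and $|v-v'|$ are at least $\eta$, and $\tau,\tau'\le\log(1/\eta)$. Let $\cK_\eta$ be
$\cK$ with the same restrictions.

Let $\cN_n(a)$ be the marked tree of the non-backtracking paths of length at most $n$ which
start at $\ell_a$. Let $\cN_n^\ell$ be the first $n$ generations of the random tree with
root $\ell$ in which the children of each ray form a Poisson process of intensity $\cK_\eta$.

\begin{lemma}
\label{lem_local}
Let $\Phi$ be a function of finite rooted marked trees, continuous outside a null set for
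the limit law below, with $|\Phi|\le1+\deg(\mathrm{root})$. Suppose that $\Phi$ vanishes
unless the root is born in a given bounded interval. Then
$$\frac1N\sum_a\Phi(\cN_n(a))\to\int\E\,\Phi(\cN^\ell_n)\,\Lambda(d\ell).$$
\end{lemma}

\pf{Proof} {\em Step 1. Counting trees.} Fix a rooted tree with $k$ vertices, and sum a
test function $\phi$ of the marks over its injective embeddings in the graph. We claim that
\begin{equation}
\frac1N\sum\phi\ \to\ \int\phi\;\Lambda(d\ell_{\mathrm{root}})
\prod_{\mathrm{edges}}\cK_\eta .
\label{eq_trees}
\end{equation}
The inequalities which define an edge become equalities only on null sets. So it is enough
to count crossings of lines, against a Lipschitz $\phi$ of compact support on which the
ages and relative speeds are positive. We may replace each $\sigma$ by the time of closest
approach, which differs from it by $O(\varepsilon)$. A crossing means that the impact
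parameter is less than $\varepsilon$. We bound this indicator from above and below by
Lipschitz cutoffs between $(1-\delta)\varepsilon$ and $(1+\delta)\varepsilon$, and let
$\delta\to0$ at the end. Lemma \ref{lem_replace}, with $D=O(L)$, then replaces each
$\ell_a$ by $\pi_a$ with an error $o(N)$.

We now integrate the directions, starting from the leaves. Given a lifted ray $\ell$ and a
source $(s',x')$, put $y=\ell(s')-x'$. An exact intersection means $y=(\sigma-s')(v'-v)$,
which determines at most one direction $v'_*$. The crossing directions form an arc of
length $(4+o(1))\varepsilon/|y|$ around $v'_*$. So $N$ times their probability under the
density $g'$ tends uniformly to $2\alpha g'(v'_*)/(\pi|y|)$. Since $|y|$ is bounded below,
$N^{k-1}$ times the integrated test function converges uniformly to a continuous function
of the $k$ pairs $(p_a,g_a)$. We can therefore pass to the limit in the sum over the
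sources. Finally,
$$|y|=(\sigma-s')|v-v'|,\qquad dx'=\pi(\sigma-s')|v-v'|^2\,d\sigma\,dv' ,$$
so that $2\alpha\,dx'/(\pi|y|)=2\alpha|v-v'|\,d\sigma\,dv'$. This proves (\ref{eq_trees}).

{\em Step 2. Cycles.} Under the limit measure in (\ref{eq_trees}), two rays almost never
intersect except at the edges of the tree. Indeed, the crossing time and the direction of
a child have a joint density. From a point outside a given lifted ray, at most one
direction meets that ray. Hence only $o(N)$ embeddings span an additional edge. Now a
rooted subtree of $\cN_n(a)$ in which a ray is repeated spans a cycle of the graph,
possibly a double edge. So, for each size, there are $o(N)$ such subtrees. Thus
(\ref{eq_trees}) also holds for sums over the rooted subtrees of the trees $\cN_n(a)$.

{\em Step 3. Inclusion--exclusion.} We have $\Phi(\cN)=\sum_\Theta\hat\Phi(\Theta)$, where
$\Theta$ runs over the rooted subtrees of $\cN$ and
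$\hat\Phi(\Theta)=\sum_E(-1)^{|E|}\Phi(\Theta\setminus E)$. Here $E$ runs over the sets of
leaves other than the root. Let $Z_j$ be the number of rooted subtrees with $j$ vertices,
and truncate the sum to $|\Theta|\le j$, with $j\ge2$. The error vanishes if $|\cN|\le j$.
Otherwise, every subtree of size at most $j$ lies in one of size $j+1$. So the error is
always at most $8^{j+1}Z_{j+1}$.

The averages of the truncated sum and of $Z_{j+1}$ converge to their values for the Poisson
tree, by (\ref{eq_trees}). For this tree, $\sum_j8^j\E Z_j\le y_n<\infty$, where $y_0=8$
and $y_{i+1}=8\exp(C_My_i\log(1/\eta))$. We let $j\to\infty$. \qed

\subsection{Molecular chaos}

\pf{Proof of Proposition \ref{prop_limit}} Let $U(a,t)$ be $1$ if no collision ends the
flight of $\ell_a$ strictly before $t$, and $0$ otherwise. Call a ray {\em defective} if
its flight ends by a collision which is not an edge, or if two of its edges have the same
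time. If neither $\ell_a$ nor its neighbors are defective, then
\begin{equation}
U(a,t)=\prod_{(b,\sigma):\ \sigma<t}\big(1-U(b,\sigma)\big),
\label{eq_greedy}
\end{equation}
where the product is over the edges at $\ell_a$. In this case, an edge $(b,\sigma)$ is a
collision exactly when $U(a,\sigma)U(b,\sigma)=1$.

Put $U^0=1$, and define $U^{n+1}$ by the right-hand side of (\ref{eq_greedy}) with $U^n$ in
place of $U$. Then $U^n(a,t)$ is a function of $\cN_n(a)$. The recursion reverses order.
So $U\le U^n$ for even $n$ and $U\ge U^n$ for odd $n$, at $\ell_a$ and at its neighbors,
unless a defective ray lies within graph distance $n+2$ of $\ell_a$.

We estimate the number of these exceptional roots born in a bounded interval, counted with
weight $1+\deg$. The roots with $\tau>\log(1/\eta)$ are covered by Proposition
\ref{prop_count}(ii). For the others, the relevant defective rays lie in a time interval of
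length $C(n+2)\log(1/\eta)$. By Proposition \ref{prop_count} and (\ref{eq_trees}), there are
at most $(C_M(\eta+\eta^{\lambda/2})+o(1))N$ of them per unit time. By (\ref{eq_trees})
again, the sum of $|\cN_{n+3}(b)|^2$ over all rays born in this interval is at most $N$
times a power of $C_M\log(1/\eta)$. By the Cauchy--Schwarz inequality, the weighted number
of exceptional roots, divided by $N$, tends to zero when $N\to\infty$ and then $\eta\to0$,
at fixed $n$.

On the Poisson tree, the expectation of $U^n(\ell,t)$ converges, as $\eta\to0$, to the
function $P^n(\ell,t)$ defined by $P^0=1$ and
$$P^{n+1}(\ell,t)=\exp\Big(-\int_{\sigma<t}\cK(\ell;d\sigma,d\ell')P^n(\ell',\sigma)\Big)
=\exp\Big(-\int_{s_+}^t\nu(u^n)(\sigma,\ell(\sigma),v)\,d\sigma\Big).$$
Here $t\in I_\ell$, the value does not depend on $\tau$, and
$$u^n(t,x,v)=\int_{s<t}G(s,x-(t-s)v,v)\,e^{-\lambda(t-s_+)}P^n(\ell,t)\,ds ,$$
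where $\ell$ is the ray with source $(s,x-(t-s)v)$ and velocity $v$. In other words,
$$\big(\partial_t+v\cdot\nabla_x+\lambda+\nu(u^n)\big)u^{n+1}=G,$$
with datum $f_0$ if $t_0=0$. The functions $u^{2n}$ decrease to a limit $u^+\le C_M$. The
functions $u^{2n+1}$ increase to a limit $u^-\le u^+$. These limits satisfy
$$\big(\partial_t+v\cdot\nabla_x+\lambda+\nu(u^\mp)\big)u^\pm=G .$$
The kernel of $\nu$ is symmetric, so $\int u^+\nu(u^-)\,dv=\int u^-\nu(u^+)\,dv$. Therefore
$$\frac d{dt}\iint(u^+-u^-)\,dx\,dv=-\lambda\iint(u^+-u^-)\,dx\,dv .$$
If $t_0=0$, the integral vanishes initially. If $t_0=-\infty$, it is bounded for all
negative times. In both cases $u^+=u^-=:u$, and $P^n$ converges almost everywhere.

We apply Lemma \ref{lem_local} to $\phi\,U^n(a,t)$, to $\phi\,U^n(a,s_++\tau)$, and to
$\sum_{(b,\sigma)}\phi\,U^n(a,\sigma)U^n(b,\sigma)$, with nonnegative test functions $\phi$
and times before $t_\infty$. For the last one, the Mecke formula for Poisson processes
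produces the factor $P^n(\ell,\sigma)P^n(\ell',\sigma)$. Proposition \ref{prop_count}(ii)
disposes of the roots born in the distant past. We let $N\to\infty$, then $\eta\to0$, then
$n\to\infty$ along even and odd values. We obtain three limits:
\begin{itemize}
\item[-] $\mu^N_t\to u(t)$ for $t_0<t<t_\infty$;
\item[-] the empirical measure of the tumbles converges to $\lambda u(t,x,v)$;
\item[-] that of the ordered colliding pairs converges to
$2\alpha|v-v'|\,u(t,x,v)\,u(t,x,v')$.
\end{itemize}
The last limit is the molecular chaos assumption of \cite{BDG}. Each tumble and each ordered
colliding pair produces one of the laws $\pi_a$. Hence $G=\Gamma(u)$ for $t_0<t<t_\infty$,
and $u$ solves (\ref{eq_BDG}). Finally, (H1) gives
$d(\mu^N_t,\mu^N_{t'})\le C_M(|t-t'|+R_0)$. This extends the convergence to the endpoints,
and covers the case $t_\infty=t_0=0$. \qed

\subsection{End of the proofs}

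It remains to show that (H1) is not violated. We do this by recovering it with a constant
that depends only on the size of the limit solution.

\begin{lemma}
\label{lem_H1}
For each $C_0$ there is $M_0$ with the following property. If $M\ge M_0$ and the solution in
Proposition \ref{prop_limit} satisfies $u\le C_0$, then (H1) is not violated at $t_N$ for
large $N$.
\end{lemma}

\pf{Proof} Put $G_N(z)=S(z,R_0)/V\le M+1$. By Proposition \ref{prop_limit}, $G_N$ converges
weakly-$*$ to a function which is bounded in terms of $C_0$ and $\|f_0\|_\infty$ only.

For any source $p$, the set of $(r,v)$ with $\|z-r(1,v)-p\|\le50R_0$ has measure at least
$cR_0\,w(p;z,10R_0)$ for $e^{-\lambda r}dr\,dv$. Cover $B(0,50)$ by finitely many balls
$B(y_i,1)$, and put $\tilde\cT e(z)=\sum_i\cT e(z+R_0y_i)$. Then
$W(z,10R_0)\le CNR_0^2\,\tilde\cT G_N(z)$, and (\ref{eq_quadratic}) becomes
\begin{equation}
G_N\le C\,(1+\tilde\cT G_N)^2 .
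\label{eq_closed}
\end{equation}
Below, the constants $C_1,\dots,C_4$ depend on $C_0$ but not on $M$. By Lemma
\ref{lem_average}(i), $\tilde\cT G_N\le C_1+e_N$, where $0\le e_N\le C_M$ and $e_N\to0$ in
$L^1_{\mathrm{loc}}$. Using (\ref{eq_closed}) three times, we get in turn
$$G_N\le C_2+C_Me_N,\qquad G_N\le C_3+C_M\tilde\cT e_N,\qquad
G_N\le C_4+C_M\tilde\cT^2e_N .$$
By Lemma \ref{lem_average}(ii), $\tilde\cT^2e_N\to0$ locally uniformly. A violation at $t_N$
takes place in a ball which contains a source born at $t_N$, hence in a fixed compact subset
of $\R\times\Tt$. So we may take $M_0=C_4+1$. \qed

\pf{Proof of Theorem \ref{thm_finite}} Choose $M$ by Lemma \ref{lem_H1}, with
$C_0=\|f\|_\infty$, and take $K=1$. Suppose that, for infinitely many $N$, there is an
outcome in $\Omega_N$ for which the process is stopped by time $T$, or for which
$d(\mu^N_t,f(t))>\delta$ at some $t\le T$. Let $t_N$ be the infimum of such times. By
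Proposition \ref{prop_limit} and uniqueness, $u=f$ on $[0,t_\infty]$. Hence
$d(\mu^N_{t_N},f(t_N))\to0$, so the process must have been stopped at $t_N$. This contradicts
Proposition \ref{prop_H2} and Lemma \ref{lem_H1}. Therefore the conclusion holds on
$\Omega_N$ for all large $N$. \qed

\pf{Proof of Theorem \ref{thm_long}} Let $C_0$ bound $f$ and the elements of $\cA$, and
choose $M$ by Lemma \ref{lem_H1}. Let $\delta_0$ be given by Lemma \ref{lem_compact}(ii) for
the bound $C_M$ of Proposition \ref{prop_limit}. We may assume $\delta\le\delta_0$. Choose
$T$ such that $d(f(t),\cA)\le\delta/2$ for $t\ge T$. None of these choices depends on $K$.

Suppose that the conclusion fails for infinitely many $N$, for some outcome in $\Omega_N$.
Let $t_N\le N^K$ be the infimum of the times at which either (H1) is violated, or $t\ge T$
and $d(\mu^N_t,\cA)>\delta$. Let $u$ be given by Proposition \ref{prop_limit}.

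If $t_N$ is bounded, then $u=f$. If $t_N\to\infty$, then $u$ is a time translate of an
ancient solution, with $u\le C_M$ and $d(u(t),\cA)\le\delta_0$ for all $t$. By Lemma
\ref{lem_compact}(ii), it stays in $\cA$. In both cases $u\le C_0$, so Lemma \ref{lem_H1}
excludes a violation of (H1). In both cases we also have
$d(\mu^N_{t_N},\cA)\le\delta/2+o(1)$ whenever $t_N\ge T$ before the shift. This excludes the
other possibility and ends the proof. \qed

\end{document}
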